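\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\I}{\mathbf I}
\newcommand{\En}{\mathcal E}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\supp}{supp}

\title{Multi-parameter trace inequalities for all exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the $L^p\to L^q(\mu)$ trace inequality for the Hardy operator on a product of $n$ trees, with a product weight and an arbitrary measure $\mu$, for all $n$, $1<p<\infty$ and $0<q<\infty$. For $p\le q$ it suffices to test on single boxes. For $q<p$ the criterion is the integrability of a Wolff potential. The box criterion was known for $p=q=2$; the case $p=q\ne2$ was open already for two parameters. We also prove the capacitary strong type inequality and the surrogate maximum principle for all $n$ and $p$. As applications we describe the trace measures for product Riesz and Bessel potentials and the Carleson measures for the analytic Besov spaces of the polydisc, and we extend the trace theorems of Tanaka and Terasawa to products of filtered measure spaces.
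\end{abstract}

\maketitle

\section{Introduction}

The one-parameter theory of trace inequalities $\|Tf\|_{L^q(\mu)}\le C\|f\|_p$ for potential operators rests on three results. These are the capacitary strong type inequality of Maz'ya, Adams, Dahlberg and Hansson (see \cite[Chapter 7]{AH}), the testing theorem of Kerman and Sawyer \cite{KS} for $p\le q$, and the Wolff potential criterion of Cascante, Ortega and Verbitsky \cite{COV} for $q<p$. Tanaka and Terasawa \cite{TT} carried the last two over to filtered measure spaces. The proofs use the maximum principle, maximal inequalities for arbitrary measures, or stopping times, and these tools are lost in several parameters. We show that the three theorems nevertheless hold in any number of parameters.

\subsection*{Setting}
Throughout, $1<p<\infty$ and $s=p'=p/(p-1)$, so that $(p-1)(s-1)=1$. A \emph{tree} is a finite partially ordered set in which the elements above any given element form a chain. An \emph{$n$-tree} is a product $T=T_1\times\dots\times T_n$ of trees, with the product order. The model is a family of dyadic rectangles ordered by inclusion. We fix a \emph{product weight} $w(Q)=w_1(Q_1)\cdots w_n(Q_n)>0$. All functions and measures on $T$ are nonnegative. Put
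\[
\I f(x)=\sum_{Q\ge x}w(Q)f(Q),\qquad \|f\|^p=\sum_Q w(Q)f(Q)^p,\qquad
\cp E=\min\{\|f\|^p:\I f\ge\one_E\}.
\]
For a measure $\nu$ let $|\nu|$ be its mass and $\nu[Q]=\nu\{x:x\le Q\}$. Its \emph{Wolff potential} is
\[
W^\nu(x)=\sum_{Q\ge x}w(Q)\,\nu[Q]^{s-1}.
\]
Let $N_q(\mu)$ be the best constant in $\|\I f\|_{L^q(\mu)}\le N_q(\mu)\|f\|$, and define
\begin{equation}\label{eq:test}
[\mu]_q=\begin{cases}
\displaystyle\sup_{R:\,\mu[R]>0}\ \mu[R]^{-1/q'}\Big(\sum_{Q\le R}w(Q)\mu[Q]^s\Big)^{1/s},& p\le q<\infty,\\[14pt]
\big\|(W^\mu)^{1/s}\big\|_{L^r(\mu)},\quad \frac1r=\frac1q-\frac1p,&0<q<p.
\end{cases}
\end{equation}
Implied constants depend on $n$, $p$ and the other exponents in a statement, but never on the trees, the weight or the measures.

\subsection*{Previous results}
For $p=2$, Arcozzi, Mozolyako, Perfekt and Sarfatti \cite{AMPS} proved the capacitary strong type inequality on the unweighted bi-tree. For $p=q=2$ the equivalence $N_2(\mu)\approx[\mu]_2$ was proved for $n=2$ in \cite{AMPVZ} and for $n=3$ in \cite{MPVZ}. Very recently Paparizos and Psaromiligkos \cite{PP} proved it for every $n$, with the sharp constant, together with a capacitary characterization. Theirs is a Hilbert space argument, based on traces of powers of matrices. For general non-product weights the equivalence is false \cite{MPV1}.

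Mozolyako, Psaromiligkos and Volberg \cite{MPV2} singled out two simplest open cases: $n=4$, $p=2$, now settled by \cite{PP}, and $n=2$, $p\neq2$. They gave counterexamples to the natural $L^p$ versions of the lemmas used for $p=2$. For general $p$, results were known in special situations, such as the product of two chains \cite{Sa} and product Riesz kernels with $p<q$ \cite{KM}.

\subsection*{New results}

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $1<p<\infty$. On every $n$-tree with a product weight,
\[
N_q(\mu)\approx[\mu]_q\qquad\text{for all measures $\mu$ and all }0<q<\infty,
\]
and for all $f$,
\begin{equation}\label{eq:sci}
\int_0^\infty\cp\{\I f>t\}\,t^{p-1}\,dt\lesssim\|f\|^p.
\end{equation}
\end{theorem}

This follows from two substitutes for the maximum principle. Call $\nu$ \emph{admissible} if $W^\nu\le1$ on $\supp\nu$. For $n\ge2$ such a potential may be arbitrarily large elsewhere.

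\begin{theorem}[Surrogate maximum principle]\label{thm:smp}
If $\nu$ is admissible, $0<\varepsilon<1$ and $\rho>p-1$, then
\begin{align}
\sum_{Q:\,W^\nu(Q)\le\delta}w(Q)\nu[Q]^s&\lesssim\delta^{1-\varepsilon}|\nu|&&(0<\delta\le1),\label{eq:smp}\\
\cp\{W^\nu>t\}&\lesssim t^{-\rho}|\nu|&&(t>0).\label{eq:tail}
\end{align}
\end{theorem}

For $p=2$, \eqref{eq:smp} was known for $n=2$ \cite{MPVZ2}, and for $n=3$ with a fixed $\varepsilon$ \cite{MPVZ}. Mozolyako and Volberg \cite{MV} showed that $\varepsilon=0$ is impossible, and noted that no estimate of this kind was known for $n=4$.

\begin{theorem}[Majorant principle]\label{thm:maj}
For every $f$ there are a decreasing function $U\ge\I f$ and a function $h$ with $\|h\|\lesssim\|f\|$ such that
\begin{equation}\label{eq:maj}
U(x)\le\sum_{Q\ge x,\ U(Q)\ge U(x)/2}w(Q)h(Q)\qquad(x\in T).
\end{equation}
\end{theorem}

Here \emph{decreasing} means that $U(x)\ge U(Q)$ whenever $x\le Q$. Every $\I f$ is decreasing.

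Section \ref{sec:app} contains the applications to product Riesz and Bessel potentials, to the Besov spaces of the polydisc, and to filtered measure spaces. We do not obtain sharp constants.

The main new tool is the exchange inequality of Lemma \ref{lem:exchange}. The Leibniz rule for $\I\varphi\cdot\I f$ produces mixed terms, in which $f$ is summed in a set $A$ of variables and $\varphi$ in the others. The lemma moves all the summations away from $f$, and it needs Theorem \ref{thm:smp} only in $|A|$ parameters. Powers of $\I f$ can be expanded so that only sets with $|A|<n$ occur. This allows an induction on $n$.

\section{Preliminaries}

For $D\subset T$ put
\[
W_D^\nu=\I(\one_D\,\nu[\cdot]^{s-1}),\qquad
\En_D(\nu)=\sum_{Q\in D}w(Q)\nu[Q]^s=\int W^\nu_D\,d\nu=\big\|\one_D\,\nu[\cdot]^{s-1}\big\|^p,
\]
and $\En=\En_T$. By H\"older's inequality,
\begin{equation}\label{eq:dual}
\int\I(\one_Df)\,d\nu=\sum_{Q\in D}w(Q)f(Q)\nu[Q]\le\|f\|\,\En_D(\nu)^{1/s}.
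\end{equation}
H\"older's inequality also gives $(\I f)^p\le(W^\nu)^{p-1}\,\I(f^p/\nu[\cdot])$ on $\supp\nu$. Hence
\begin{equation}\label{eq:schur}
\int(\I f)^p(W^\nu)^{1-p}\,d\nu\le\|f\|^p .
\end{equation}
If $\nu$ is admissible, then $\En(\nu)\le|\nu|$, every restriction $\nu_E=\one_E\nu$ is admissible, and $\nu(E)\le\cp E$ by \eqref{eq:schur}.

Define $\|F\|_*=\min\{\|f\|:\I f\ge F\}$. This functional is monotone, homogeneous and subadditive. Since $\I(\sup_jf_j)\ge\sup_j\I f_j$, we also have $\|\sup_jF_j\|_*^p\le\sum_j\|F_j\|_*^p$. So $\cp$ is subadditive, and for $t,\rho>0$,
\begin{equation}\label{eq:star}
t^p\cp\{F>t\}\le\|F\|_*^p,\qquad \|F^{\rho/p}\|_*^p\le2^\rho\sum_{j\in\Z}2^{j\rho}\cp\{F>2^j\}.
\end{equation}

Let $A\subset\{1,\dots,n\}$. \emph{The letter $B$ always denotes the complement of $A$.} Write $T=T_A\times T_B$ and $w=w_Aw_B$. Let $\I_A$ and $\I_B$ be the operator $\I$ in the respective variables, with $\I_\emptyset$ the identity. Two elements $Q,R\ge x$ are comparable in each coordinate, so they have a coordinatewise minimum $Q\wedge R\ge x$. Because $w$ is a product, every $S\in T$ satisfies the Leibniz rule
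\begin{equation}\label{eq:leibniz}
\sum_{\substack{Q\wedge R=S\\ Q_A\le R_A,\ Q_B\ge R_B}}w(Q)\varphi(Q)\,w(R)f(R)=w(S)\,\I_B\varphi(S)\,\I_Af(S).
\end{equation}
Indeed, the sum is over $Q=(S_A,\beta)$ and $R=(\alpha,S_B)$ with $\alpha\ge S_A$ and $\beta\ge S_B$, and then $w(Q)w(R)=w(S)w_A(\alpha)w_B(\beta)$.

The next lemma is a form of Marcinkiewicz interpolation.

\begin{lemma}\label{lem:sum}
Let $\mathfrak m$ be a measure on $T$ or the set function $\cp$. Let $D\subset T$ and $\rho,\sigma>0$. Suppose that $\nu=\sum_{k\in\Z}\nu_k$ is a finite sum and
\[
\mathfrak m\{W_D^{\nu_k}>2^kt\}\le c_k\,t^{-\rho}\min(t,1/t)^\sigma\qquad(t>0).
\]
Then $\sum_j2^{j\rho}\,\mathfrak m\{W_D^\nu>2^j\}\lesssim\sum_k2^{k\rho}c_k$.
\end{lemma}

\begin{proof}
Choose $\tau>0$ with $2\tau(\rho+\sigma)\le\sigma/2$. For every $j$ we have $W_D^\nu\lesssim\sum_k2^{\tau|k-j|}W_D^{\nu_k}$. This follows from the subadditivity of $y^{s-1}$ if $s\le2$, and from H\"older's inequality if $s>2$. So there is an integer $L=L(p,\tau)$ such that
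\[
\{W_D^\nu>2^{j+L}\}\subset\bigcup_k\{W_D^{\nu_k}>2^{j-2\tau|k-j|}\}.
\]
On the $k$th set on the right, $\mathfrak m$ is at most $c_k2^{(k-j)\rho}2^{-\sigma|k-j|/2}$. Multiply by $2^{j\rho}$ and sum over $j$ and $k$.
\end{proof}

\section{Proof of the surrogate maximum principle}

Let $(H_n)$ be the statement that Theorem \ref{thm:smp} holds on all $n$-trees with product weights.

\subsection{Two consequences of $(H_n)$}

\begin{lemma}\label{lem:cons}
Assume $(H_n)$, and let $\nu$ be a measure on an $n$-tree.
\begin{enumerate}
\item[(i)] For $\gamma>0$ we have $\big\|(W^\nu)^{(\gamma+p-1)/p}\big\|_*^p\lesssim\int(W^\nu)^\gamma\,d\nu$.
\item[(ii)] If $W^\nu\le\Lambda$ on $\supp\nu$ and $0<\varepsilon<p-1$, then for all $f$,
\[
\int(\I f)^p\,d\nu\lesssim\Lambda^\varepsilon\sum_{Q:\,\nu[Q]>0}w(Q)f(Q)^p\,W^\nu(Q)^{p-1-\varepsilon}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\nu_k$ be the restriction of $\nu$ to $\{2^{k-1}<W^\nu\le2^k\}$. Then $2^{-k(p-1)}\nu_k$ is admissible, with potential $2^{-k}W^{\nu_k}$. Put $\rho=\gamma+p-1$. By \eqref{eq:tail} with the exponents $\rho\pm\gamma/2$,
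\[
\cp\{W^{\nu_k}>2^kt\}\lesssim2^{-k(p-1)}|\nu_k|\,t^{-\rho}\min(t,1/t)^{\gamma/2}.
\]
Lemma \ref{lem:sum} and \eqref{eq:star} give $\|(W^\nu)^{\rho/p}\|_*^p\lesssim\sum_k2^{k\gamma}|\nu_k|$, which is (i).

(ii) Multiplying $\nu$ by a constant, we may assume that $\Lambda=1$. Choose $0<\sigma<1$ with
\begin{equation}\label{eq:sigma}
(1-\sigma)^2(p-1)>p-1-\varepsilon .
\end{equation}
Let $0<\delta\le1$ and $D=\{W^\nu\le\delta\}$. For every $E\subset T$ we have $D\subset\{W^{\nu_E}\le\delta\}$. So \eqref{eq:smp} gives $\En_D(\nu_E)\le K\nu(E)$ with $K=C\delta^{1-\sigma}$.

Let $F=\{W_D^{\nu_E}>t\}$. By \eqref{eq:dual},
\[
t\,\nu(F)\le\En_D(\nu_E)^{1/p}\,\En_D(\nu_F)^{1/s}\le K\nu(E)^{1/p}\nu(F)^{1/s},
\]
so $\nu(F)\le K^pt^{-p}\nu(E)$. On the other hand, \eqref{eq:tail} with $\rho=p\pm\frac12$ gives
\[
\nu(F)\le\cp F\lesssim t^{-p}\min(t,1/t)^{1/2}\nu(E).
\]
A geometric mean of these two bounds is
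\[
\nu\{W_D^{\nu_E}>t\}\lesssim K^{p(1-\sigma)}\,t^{-p}\min(t,1/t)^{\sigma/2}\,\nu(E).
\]

Given a function $g$, let $E_k=\{2^{k-1}<g^{s-1}\le2^k\}$ and $\nu_k=g\,\nu_{E_k}$. Then $W_D^{\nu_k}\le2^kW_D^{\nu_{E_k}}$, and Lemma \ref{lem:sum} with $\mathfrak m=\nu$ and $\rho=p$ yields
\[
\int(W_D^{g\nu})^p\,d\nu\lesssim K^{p(1-\sigma)}\int g^s\,d\nu .
\]
Hence $\En_D(g\nu)=\int g\,W_D^{g\nu}\,d\nu\lesssim K^{1-\sigma}\int g^s\,d\nu$. By \eqref{eq:dual} and duality,
\[
\|\I(\one_Df)\|_{L^p(\nu)}\lesssim\delta^{(1-\sigma)^2/s}\|f\| .
\]
Only those $Q$ with $\nu[Q]>0$ contribute to $\int(\I f)^p\,d\nu$, and they satisfy $0<W^\nu(Q)\le1$. Split them into the sets $\{2^{-k-1}<W^\nu\le2^{-k}\}$, $k\ge0$, and apply the last estimate with $\delta=2^{-k}$ to each piece of $f$. The triangle inequality then gives (ii), the resulting geometric series being convergent by \eqref{eq:sigma}.
\end{proof}

\subsection{The exchange inequality}

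\begin{lemma}\label{lem:exchange}
Let $A\subset\{1,\dots,n\}$, and assume that $A=\emptyset$ or that $(H_{|A|})$ holds. Let $0<\theta<1$. For every $\varphi$ there is $\psi$ with $\|\psi\|\lesssim\|\varphi\|$ such that
\begin{equation}\label{eq:exchange}
\big\|\one_{\{V\le\lambda\}}\,\I_B\varphi\cdot\I_Af\big\|\lesssim\lambda^\theta\,\big\|\one_{\{V\le\lambda\}}\,f\,V^{1-\theta}\big\|
\end{equation}
for every decreasing $V\ge\I\psi$, every $f$ and every $\lambda>0$.
\end{lemma}

\begin{proof}
If $A=\emptyset$, take $\psi=\varphi$. Otherwise fix $t$ with
\[
1<t<\min\{p,\,s,\,1/(1-\theta)\},
\]
and put
\[
c=(t-1)(p-1)\in(0,1),\qquad \varepsilon=(p-1)\big(1-t(1-\theta)\big)\in(0,p-1).
\]
In this proof, potentials and energies are those of $(T_A,w_A)$. For a function $h$ on $T_A$ define
\[
Gh(a)=\big(W^{w_Ah^p}(a)\big)^{1/s}
=\Big(\sum_{\alpha\ge a}w_A(\alpha)\Big(\sum_{a'\le\alpha}w_A(a')h(a')^p\Big)^{s/p}\Big)^{1/s}.
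\]
The number $Gh(a)^t$ is a mixed $\ell^{s/t}(\ell^{p/t})$ seminorm of $h^t$. Both exponents exceed $1$, so Minkowski's inequality gives, for $\lambda_j\ge0$,
\begin{equation}\label{eq:convex}
\Big[G\Big(\big(\textstyle\sum_j\lambda_jh_j^t\big)^{1/t}\Big)\Big]^t\le\sum_j\lambda_j(Gh_j)^t .
\end{equation}

\emph{Step 1: factorization of a slice.} Fix $\beta\in T_B$ and consider the measure $\zeta=w_A\,\varphi(\cdot,\beta)^p$ on $T_A$. There is a measure $\eta$ with
\begin{equation}\label{eq:fixed}
(W^\eta)^c\,\eta=\zeta .
\end{equation}
To see this, minimize
\[
\frac1s\,\En(\eta)+\frac c{1-c}\sum_{a\in\supp\zeta}\zeta(a)^{1/c}\,\eta(a)^{1-1/c}
\]
over all $\eta$ with $\supp\eta=\supp\zeta$. The functional tends to infinity when any point mass $\eta(a)$ tends to $0$ or to $\infty$, so a minimizer exists. Differentiating in $\eta(a)$ gives $W^\eta(a)=(\zeta(a)/\eta(a))^{1/c}$, which is \eqref{eq:fixed}.

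Put $h_\beta=(\eta/w_A)^{1/p}$ and $v_\beta=(Gh_\beta)^t=(W^\eta)^{t/s}$. Since $c/p=(t-1)/s$, equation \eqref{eq:fixed} says that
\begin{equation}\label{eq:factor}
\varphi(\cdot,\beta)=h_\beta\,v_\beta^{1-1/t}.
\end{equation}
Since $(c+p-1)/p=t/s$, Lemma \ref{lem:cons}(i) with $\gamma=c$ provides $\psi_\beta$ such that $v_\beta\le\I_A\psi_\beta$ and
\[
\sum_aw_A(a)\psi_\beta(a)^p\lesssim\int(W^\eta)^c\,d\eta=\sum_aw_A(a)\varphi(a,\beta)^p .
\]
Define $\psi(a,\beta)=\psi_\beta(a)$. Then $\|\psi\|\lesssim\|\varphi\|$, and any $V\ge\I\psi$ satisfies
\begin{equation}\label{eq:V}
\sum_{\beta\ge b}w_B(\beta)v_\beta(a)\le V(a,b).
\end{equation}

\emph{Step 2: summation of the slices.} Fix $b\in T_B$, and put
\[
V_b=V(\cdot,b),\qquad H=\Big(\sum_{\beta\ge b}w_B(\beta)h_\beta^t\Big)^{1/t}.
\]
Apply H\"older's inequality to the sum of \eqref{eq:factor} over $\beta\ge b$, and apply \eqref{eq:convex} to $H$. In view of \eqref{eq:V}, we get
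\begin{equation}\label{eq:two}
\I_B\varphi(\cdot,b)\le H\,V_b^{1-1/t},\qquad (GH)^t\le V_b .
\end{equation}

\emph{Step 3: a trace inequality on $T_A$.} Let $\omega=w_AH^p\one_{\{V_b\le\lambda\}}$. By \eqref{eq:two}, $W^\omega\le V_b^{s/t}$ everywhere. In particular $W^\omega\le\lambda^{s/t}$ on $\supp\omega$. Also, $\omega[a]>0$ implies $V_b(a)\le\lambda$, because $V$ is decreasing. By \eqref{eq:two} and Lemma \ref{lem:cons}(ii),
\begin{align*}
\sum_{a:\,V_b(a)\le\lambda}w_A(a)\big(\I_B\varphi\cdot\I_Af\big)(a,b)^p
&\le\lambda^{p-p/t}\int\I_Af(\cdot,b)^p\,d\omega\\
&\lesssim\lambda^{p-(p-\varepsilon s)/t}\sum_{a:\,V_b(a)\le\lambda}w_A(a)f(a,b)^p\,V_b(a)^{(p-\varepsilon s)/t}.
\end{align*}
By the choice of $\varepsilon$ we have $(p-\varepsilon s)/t=p(1-\theta)$. Multiply by $w_B(b)$ and sum over $b$.
\end{proof}

\subsection{Powers of a potential}

\begin{lemma}\label{lem:power}
Assume $(H_k)$ for $1\le k<n$. Let $f$ be a function on an $n$-tree such that $\|f\cdot\I\psi\|\le M\|\psi\|$ for all $\psi$. Then for every real $m\ge1$,
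\[
\|(\I f)^m\|_*\lesssim M^{m-1}\|f\|.
\]
\end{lemma}

\begin{proof}
We may assume that $f\ne0$ and, after dividing $f$ by $M$, that $M=1$. Replacing $(w,f)$ by $(cw,f/c)$ changes neither $\I f$ nor the hypothesis, and it multiplies both $\|f\|$ and $\|\cdot\|_*$ by $c^{-1/s}$. So we may also assume that $\|f\|=1$.

Put $u=\I f$. The case $m=1$ is trivial, and $u^m\le u+u^{m_1}$ for $1\le m\le m_1$. It therefore suffices to pass from $m$ to $m+\frac12$. Suppose that $u^m\le\I\varphi$ with $\|\varphi\|\lesssim1$.

Write $x=(x_1,x')$. We apply the elementary inequality
\[
\Big(\sum_ia_i\Big)^{m+1}\le(m+1)\sum_ia_i\Big(\sum_{j\ge i}a_j\Big)^m
\]
along the chain above $x_1$, and then use \eqref{eq:leibniz}:
\begin{align*}
\frac{u(x)^{m+1}}{m+1}&\le\sum_{R\ge x}w(R)f(R)\,u(R_1,x')^m\\
&\le\sum_{\substack{Q,R\ge x\\ Q_1\ge R_1}}w(Q)\varphi(Q)\,w(R)f(R)
\le\sum_{A\not\ni1}\I\big(\I_B\varphi\cdot\I_Af\big)(x).
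\end{align*}
All the sets $A$ here have fewer than $n$ elements. Let $\psi_A$ be given by Lemma \ref{lem:exchange} with $\theta=1/(4m+2)$. Put $\psi=f+\sum_{A\not\ni1}\psi_A$ and $V=\I\psi\ge u$. Then $\|V\|_*\le\|\psi\|\lesssim1$, and by H\"older's inequality and the hypothesis,
\[
\|fV^{1-\theta}\|\le\|f\|^\theta\|fV\|^{1-\theta}\lesssim1 .
\]
If $V(x)\le\lambda$, then $V(S)\le\lambda$ for all $S\ge x$. So the bound for $u^{m+1}$ and \eqref{eq:exchange} give $\|u^{m+1}\one_{\{V\le\lambda\}}\|_*\lesssim\lambda^\theta$. Summing over $\lambda=2^k$, $k\ge1$, we obtain
\[
\|F\|_*\lesssim1,\qquad\text{where }F=u^{m+1}V^{-2\theta}\one_{\{V>1\}}.
\]
Where $V\le1$ we have $u^{m+1/2}\le V$. Where $V>1$ we have
\[
u^{m+1/2}=u^{\frac{m+1}{1+2\theta}}=F^{\frac1{1+2\theta}}\,V^{\frac{2\theta}{1+2\theta}}\le F+V .
\]
Hence $\|u^{m+1/2}\|_*\lesssim1$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:smp}]
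Assume $(H_k)$ for $1\le k<n$; for $n=1$ nothing is assumed. Fix $T$, $w$ and $\delta$. Let $K\le1$ be the least constant such that
\[
\En_{\{W^\nu\le\delta\}}(\nu)\le K|\nu|\qquad\text{for all admissible }\nu .
\]
Take an admissible $\nu\neq0$. Put $D=\{W^\nu\le\delta\}$ and $f=\one_D\,\nu[\cdot]^{s-1}$, and consider the measure $\omega=wf^p$. For $R\in T$ and $E=\{x:x\le R\}$,
\[
\omega[R]=\sum_{Q\le R,\ Q\in D}w(Q)\nu[Q]^s\le\En_{\{W^{\nu_E}\le\delta\}}(\nu_E)\le K\nu[R].
\]
Thus $W^\omega\le K^{s-1}W^\nu\le K^{s-1}\delta$ on $D\supset\supp\omega$. By \eqref{eq:schur},
\[
\|f\cdot\I\psi\|^p=\int(\I\psi)^p\,d\omega\le K\delta^{p-1}\|\psi\|^p .
\]
Since $\|f\|^p\le|\nu|$, Lemma \ref{lem:power} gives
\begin{equation}\label{eq:moments}
\|(W_D^\nu)^m\|_*\lesssim(K\delta^{p-1})^{(m-1)/p}\,|\nu|^{1/p}\qquad(m\ge1).
\end{equation}
By Jensen's inequality, \eqref{eq:dual} and $\En(\nu)\le|\nu|$,
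\[
\Big(\frac{\En_D(\nu)}{|\nu|}\Big)^m\le\frac1{|\nu|}\int(W_D^\nu)^m\,d\nu\lesssim(K\delta^{p-1})^{(m-1)/p}.
\]
Taking the supremum over $\nu$ gives $K^m\lesssim(K\delta^{p-1})^{(m-1)/p}$, that is,
\[
K\lesssim\delta^{(m-1)/(m-1+s)}.
\]
For large $m$ this proves \eqref{eq:smp}.

If $\delta=1$, then $D$ contains every $Q$ with $\nu[Q]>0$, so $W_D^\nu=W^\nu$. Then \eqref{eq:moments} and \eqref{eq:star} prove \eqref{eq:tail} for $t\ge\frac12$. Now let $t<\frac12$. On $\{W^\nu\le2t\}$ we have $W^\nu=W^\nu_{\{W^\nu\le2t\}}$, so \eqref{eq:smp} gives
\[
\cp\{t<W^\nu\le2t\}\le t^{-p}\,\En_{\{W^\nu\le2t\}}(\nu)\lesssim t^{-(p-1+\varepsilon)}|\nu|.
\]
Choose $\varepsilon$ with $p-1+\varepsilon\le\rho$ and sum over $t,2t,4t,\dots$, up to the range already treated. This proves \eqref{eq:tail}.
\end{proof}

From now on Lemmas \ref{lem:cons} and \ref{lem:exchange} are available for all $n$ and $A$. We record one more consequence. For finitely many admissible measures $\nu_k$,
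\begin{equation}\label{eq:orth}
\En\Big(\sum_k2^{k(p-1)}\nu_k\Big)\lesssim\sum_k2^{kp}|\nu_k| .
\end{equation}
Indeed, $\En(\nu)\le\|W^\nu\|_*^p$ for every $\nu$, by \eqref{eq:dual}. Now use \eqref{eq:star} and Lemma \ref{lem:sum} with $\rho=p$; its hypothesis holds with $c_k=C|\nu_k|$ by \eqref{eq:tail}.

\section{Proof of Theorems \ref{thm:maj} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:maj}]
Let $f\ne0$ and $u=\I f$. Apply Lemma \ref{lem:exchange} with $\varphi=f$ and $\theta=\frac12$ for every $A$. Let $\Psi f$ be the sum of the resulting functions and a small positive constant. Then $\|\Psi f\|\le C_0\|f\|$ with $C_0=C_0(n,p)$, and $V=\I\Psi f>0$. For every $g$ and every integer $j\ge1$, \eqref{eq:exchange} gives
\begin{equation}\label{eq:homog}
\|V^{-j}\,\I_Bf\cdot\I_Ag\|^p\lesssim\sum_{k\in\Z}2^{-kp(j-1/2)}\sum_{\{V\le2^k\}}w\,g^pV^{p/2}\lesssim\|V^{1-j}g\|^p .
\end{equation}
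Define $\varphi_1=f$ and $\varphi_{j+1}=\sum_A\I_Bf\cdot\I_A\varphi_j$. Put $m=4n$ and $h_f=V^{1-m}\varphi_m$. By \eqref{eq:homog}, $\|h_f\|\lesssim\|f\|$. By \eqref{eq:leibniz} and induction,
\begin{equation}\label{eq:mfold}
\sum_{Q^1\wedge\dots\wedge Q^m=S}\ \prod_{l=1}^mw(Q^l)f(Q^l)\le w(S)\varphi_m(S).
\end{equation}

Fix $x$ with $u(x)>0$. Choose $Q^0,\dots,Q^m\ge x$ independently at random, each with law $w(Q)f(Q)/u(x)$, and let $S=Q^1\wedge\dots\wedge Q^m$. Then $u(S)/u(x)=\mathbb P(Q^0\ge S\mid S)$. If $Q^0\not\ge S$, then in some coordinate $Q^0$ is strictly below all of $Q^1,\dots,Q^m$. By symmetry this has probability at most $n/(m+1)<\frac14$. Markov's inequality now gives $u(S)\ge u(x)/2$ with probability at least $\frac12$. Using \eqref{eq:mfold} and $V(S)\le V(x)$, we get
\begin{equation}\label{eq:onestep}
u(x)^m\le2V(x)^{m-1}\sum_{S\ge x,\ u(S)\ge u(x)/2}w(S)h_f(S).
\end{equation}

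We remove $V$ by an iteration in the style of Rubio de Francia. Let $f_0=f$ and $f_{j+1}=\Psi f_j/(2C_0)$, so that $\|f_j\|\le2^{-j}\|f\|$. Put
\[
U=\max_{j\ge0}\I f_j,\qquad h=2(2C_0)^{m-1}\sum_{j\ge0}h_{f_j}.
\]
The maximum exists because $\I f_j\to0$. Clearly $U\ge\I f$ is decreasing and $\|h\|\lesssim\|f\|$. Given $x$, choose $j$ with $\I f_j(x)=U(x)$. Then $\I\Psi f_j(x)=2C_0\,\I f_{j+1}(x)\le2C_0U(x)$. Since $\I f_j\le U$, inequality \eqref{eq:onestep} for $f_j$ gives \eqref{eq:maj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given $f$, let $U$ and $h$ be as in Theorem \ref{thm:maj}.

\emph{The capacitary inequality.} By \eqref{eq:maj},
\[
2^{kp}\cp\{2^k<U\le2^{k+1}\}\le\big\|h\,\one_{\{2^{k-1}<U\le2^{k+1}\}}\big\|^p .
\]
Summing over $k$ and using the subadditivity of $\cp$, we get $\sum_k2^{kp}\cp\{U>2^k\}\lesssim\|h\|^p$. This proves \eqref{eq:sci}.

\emph{The case $p\le q$.} Let $E=\{x:x\le R\}$. Then
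\[
\En_E(\mu)=\int_EW_E^\mu\,d\mu\le N_q(\mu)\,\En_E(\mu)^{1/p}\mu[R]^{1/q'},
\]
so $[\mu]_q\le N_q(\mu)$.

For the converse, \eqref{eq:maj} takes the place of the integration by parts used in one parameter. It gives $U^q\le\I\varphi$ with $\varphi=(2U)^{q-1}h$. Put $\kappa=s/q'\ge1$, so that $(q-1)s=q\kappa$. Let
\[
X=\sum_Qw(Q)\mu[Q]^s\,U(Q)^{q\kappa},\qquad Y=\int\I\varphi\,d\mu=\sum_Rw(R)\varphi(R)\mu[R].
\]
By H\"older's inequality, $Y\le2^{q-1}\|h\|X^{1/s}$. By $U^q\le\I\varphi$ and Minkowski's inequality,
\[
X^{1/\kappa}\le\sum_Rw(R)\varphi(R)\Big(\sum_{Q\le R}w(Q)\mu[Q]^s\Big)^{1/\kappa}\le[\mu]_q^{q'}\,Y .
\]
Hence $Y\lesssim\|h\|\,[\mu]_q\,Y^{1/q'}$. As $Y$ is finite, $\|\I f\|_{L^q(\mu)}\le Y^{1/q}\lesssim[\mu]_q\|f\|$.

\emph{The case $q<p$.} H\"older's inequality and \eqref{eq:schur} give $N_q(\mu)\le[\mu]_q$. Conversely, let $\gamma=r/s$, so that $(\gamma+p-1)/p=\gamma/q$. By Lemma \ref{lem:cons}(i),
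\[
\Big(\int(W^\mu)^\gamma\,d\mu\Big)^{1/q}\le N_q(\mu)\,\|(W^\mu)^{\gamma/q}\|_*\lesssim N_q(\mu)\Big(\int(W^\mu)^\gamma\,d\mu\Big)^{1/p}.
\]
This is $[\mu]_q\lesssim N_q(\mu)$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Two transfer principles}\label{ssec:transfer}

\emph{Countable families.} Let $\cD_i$ be a countable family of nonempty measurable subsets of a space $X_i$, any two of which are nested or disjoint. Let $\cD$ be the family of rectangles $Q_1\times\dots\times Q_n$ with $Q_i\in\cD_i$, and let $w$ be a product weight on $\cD$. Put $\I f=\sum_Qw(Q)f(Q)\one_Q$. For a measure $\mu$ that is finite on $\cD$, define $W^\mu$, $\En(\mu)$, $N_q(\mu)$ and $[\mu]_q$ as before, with $\mu[Q]=\mu(Q)$. Admissibility now means that $W^\nu\le1$ holds $\nu$-a.e.

The equivalence $N_q(\mu)\approx[\mu]_q$ and the estimate \eqref{eq:orth} remain true. Indeed, finite subfamilies of the $\cD_i$ form an $n$-tree. Send each point covered by its rectangles to the smallest one containing it, and push the measures forward. All the quantities involved increase to their limits as the subfamilies exhaust the $\cD_i$.

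\emph{Comparison of adjoints.} Let $\mu$ be $\sigma$-finite. Let $P$ be a positive linear operator on an $L^p$ space, with $\int g\,Pf\,d\mu=\langle f,P^*g\rangle$ for $f,g\ge0$. The norm of $P:L^p\to L^q(\mu)$ equals
\begin{equation}\label{eq:maurey}
\begin{aligned}
&\sup\{\|P^*g\|_s:\ g\ge0,\ \|g\|_{L^{q'}(\mu)}\le1\}&&\text{if }q\ge1,\\
&\inf\{\|P^*g\|_s:\ g>0,\ \|1/g\|_{L^{q/(1-q)}(\mu)}\le1\}&&\text{if }q<1.
\end{aligned}
\end{equation}
The first formula is duality. The second is H\"older's inequality combined with Maurey's theorem on factorization through $L^1$ \cite{Ma}; see \cite{HV} for its use in two-weight problems. So two such operators have comparable norms for every $q$ whenever their adjoints have comparable norms on every $g\ge0$.

\subsection{Product Riesz and Bessel potentials}

On $\R^{d_1}\times\dots\times\R^{d_n}$ let $K(x)=K_1(x_1)\cdots K_n(x_n)$. Each $K_i$ is either the Riesz kernel of order $0<\alpha_i<d_i/p$ or the Bessel kernel of order $0<\alpha_i\le d_i/p$. For Bessel kernels, $K*L^p$ is the Sobolev space of dominating mixed smoothness. Let $\cD_i$ consist of the dyadic cubes of $\R^{d_i}$, restricted to side length $\ell\le1$ in the Bessel case. Put $w_i(Q_i)=\ell(Q_i)^{(\alpha_ip-d_i)(s-1)}$ and
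\[
\Cp E=\inf\{\|f\|_p^p:\ f\ge0,\ K*f\ge\one_E\}.
\]

\begin{theorem}\label{thm:riesz}
Let $\mu$ be a locally finite Borel measure and $0<q<\infty$. The best constant in $\|K*f\|_{L^q(\mu)}\le N\|f\|_p$ satisfies $N\approx[\mu]_q$. For $p\le q$ it also satisfies
\begin{equation}\label{eq:KS}
N\approx\sup_{R\in\cD,\ \mu(R)>0}\ \mu(R)^{-1/q'}\,\|K*(\one_R\mu)\|_{L^{p'}(R)}.
\end{equation}
Moreover, $\int_0^\infty\Cp\{K*f>t\}\,t^{p-1}\,dt\lesssim\|f\|_p^p$ for all $f\ge0$.
\end{theorem}

\begin{proof}
Wolff's inequality (\cite{HW}, \cite[Section 4.5]{AH}) states that
\[
\|K_i*\nu\|_s^s\approx\sum_{Q\in\cD_i}w_i(Q)\nu(Q)^s
\]
for positive measures $\nu$ on $\R^{d_i}$. Let $\nu$ be a measure on the product, and let $K'=K_2\cdots K_n$. Apply Wolff's inequality in the first variable, with the others fixed, and integrate:
\[
\|K*\nu\|_s^s\approx\sum_{Q_1}w_1(Q_1)\,\|K'*\nu(Q_1\times\cdot\,)\|_s^s .
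\]
By induction, $\|K*\nu\|_s^s\approx\En(\nu)$. Hence $N\approx[\mu]_q$ by \S\ref{ssec:transfer}.

The supremum in \eqref{eq:KS} is at most $N$, by duality. It is $\gtrsim[\mu]_q$, because on $R$ we have
\[
K*(\one_R\mu)\gtrsim\sum_{Q\subset R}\mu(Q)\one_Q\prod_i\ell(Q_i)^{\alpha_i-d_i},
\]
and the $s$th power of this sum dominates the sum of the $s$th powers.

For the last assertion take finitely many compact sets $F_k\subset\{K*f>2^k\}$. Their capacitary measures satisfy $|\nu_k|=\|K*\nu_k\|_s^s=\Cp F_k$ \cite[Section 2.5]{AH}. So $\int W^{\nu_k}\,d\nu_k\le C|\nu_k|$. Restrict $\nu_k$ to $\{W^{\nu_k}\le2C\}$ and multiply it by $(2C)^{1-p}$. This gives an admissible measure $\nu_k'$ on $F_k$ with $|\nu_k'|\approx\Cp F_k$. Let $\nu=\sum_k2^{k(p-1)}\nu_k'$ and $Z=\sum_k2^{kp}|\nu_k'|$. By \eqref{eq:orth},
\[
Z\le\int K*f\,d\nu\lesssim\|f\|_p\,\En(\nu)^{1/s}\lesssim\|f\|_p\,Z^{1/s}.
\]
Thus $\sum_k2^{kp}\Cp F_k\lesssim\|f\|_p^p$. The sets $\{K*f>2^k\}$ are open, and $\Cp$ is continuous along increasing unions \cite[Section 2.3]{AH}. The claim follows by exhaustion.
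\end{proof}

\subsection{Carleson measures for the Besov spaces of the polydisc}

For $F$ holomorphic on $\D^n$ put $\partial F=\partial_{z_1}\cdots\partial_{z_n}(z_1\cdots z_nF)$ and
\[
\|F\|_{B_p}^p=\int_{\D^n}|\partial F(z)|^p\prod_i(1-|z_i|)^{p-2}\,dA(z_i).
\]
The space $B_2$ is the Dirichlet space. For a half-open dyadic arc $I$ of normalized length $|I|\le1$ let
\[
S(I)=\{t\xi:\xi\in I,\ 1-|I|\le t<1\},\qquad\Delta(I)=S(I)\cap\{|z|<1-|I|/2\}.
\]
For $Q=I_1\times\dots\times I_n$, define $S(Q)$, $\Delta(Q)$ and $|Q|$ as products. We apply \S\ref{ssec:transfer} to the boxes $S(Q)$ with $w=1$, so that $\mu[Q]=\mu(S(Q))$.

\begin{theorem}\label{thm:besov}
Let $\mu$ be a finite measure on $\D^n$ and $1\le q<\infty$. The best constant in $\|F\|_{L^q(\mu)}\le N\|F\|_{B_p}$ satisfies $N\approx[\mu]_q$. In particular, $\mu$ is a Carleson measure for $B_p(\D^n)$ if and only if
\[
\sum_{Q\subset R}\mu(S(Q))^{p'}\le C\mu(S(R))\qquad\text{for all dyadic rectangles }R.
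\]
\end{theorem}

This description of Carleson measures is due to Arcozzi, Rochberg and Sawyer \cite{ARS} for $n=1$. For $p=2$ see \cite{MPVZ,PP}.

\begin{proof}
We show that $N\approx N_q(\mu)$. Put $f_F(Q)=|Q|\sup_{\Delta(Q)}|\partial F|$. By the sub-mean value property on slightly enlarged Whitney boxes, $\|f_F\|\approx\|F\|_{B_p}$. We have
\[
F(z)=\int_{[0,1]^n}(\partial F)(t_1z_1,\dots,t_nz_n)\,dt .
\]
The set of $t_i$ with $t_iz_i\in\Delta(I)$ has length at most $|I|$, and it is empty unless $z_i\in S(I)$. So $|F|\le\I f_F$, and $N\lesssim N_q(\mu)$.

For the converse, let $\nu$ be a finite measure with compact support in $\D^n$. Only finitely many $\nu[Q]$ are nonzero. We construct $F$ with
\begin{equation}\label{eq:holo}
\operatorname{Re}\int F\,d\nu\gtrsim\En(\nu),\qquad\|F\|_{B_p}^p\lesssim\En(\nu).
\end{equation}
Taking $\nu=g\mu$, with $g\ge0$ bounded and compactly supported, then gives $\En(g\mu)^{1/s}\lesssim N\|g\|_{L^{q'}(\mu)}$. By duality this is $N_q(\mu)\lesssim N$.

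Let $\varepsilon=1/(2n)$. Call $Q$ \emph{good} if $\nu[Q]>0$ and $\nu[Q]\ge c\,(|Q|/|P|)^{\varepsilon/2}\nu[P]$ for all $P\supset Q$. Fix $P$ and a multi-index $j$ of nonnegative integers, and consider the rectangles $Q\subset P$ with $|Q_i|=2^{-j_i}|P_i|$. Their boxes are disjoint. Hence those that violate the inequality for this $P$ contribute at most $(c\,2^{-\varepsilon|j|/2})^{s-1}\nu[P]^s$ to $\En(\nu)$, where $|j|=\sum_ij_i$. Summing over $P$ and $j$, we see that for a small $c=c(n,p)$ the good rectangles carry at least half of $\En(\nu)$.

Let $f(Q)=\nu[Q]^{s-1}$ for good $Q$, and $f(Q)=0$ otherwise. For fixed $P$ and $j$ there are at most $c^{-1}2^{\varepsilon|j|/2}$ good rectangles. Therefore
\begin{equation}\label{eq:ftilde}
\tilde f(P):=\sum_{Q\subset P}(|Q|/|P|)^\varepsilon f(Q)\lesssim\nu[P]^{s-1}.
\end{equation}
Let $z_I$ be $1-|I|$ times the midpoint of $I$, and define
\[
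k_I(z)=\Big(\frac{|I|}{1-\bar z_Iz}\Big)^\varepsilon,\qquad F(z)=\sum_Qf(Q)\prod_ik_{Q_i}(z_i).
\]
Each product has argument in $[-\pi/4,\pi/4]$ everywhere, and modulus $\gtrsim1$ on $S(Q)$. This gives the first inequality in \eqref{eq:holo}.

For $z\in\Delta(J)$ we have
\[
|J|\,|(zk_I)'(z)|\lesssim\kappa(J,I):=\frac{|J|\,|I|^\varepsilon}{(|I|+|J|+\operatorname{dist}(I,J))^{1+\varepsilon}} .
\]
Let $\kappa_0(J,I)=\kappa(J,I)\one_{\{|I|\ge|J|\}}$. The part of this matrix with $|I|=2^l|J|$ has row sums $\lesssim2^{-l}$ and column sums $\lesssim1$, so its norm on $\ell^p$ is $\lesssim2^{-l/s}$. Hence $\kappa_0$ and its tensor power $\kappa_0^{\otimes n}$ are bounded on $\ell^p$. Moreover,
\[
\kappa(J,I)\lesssim\sum_{I'\supset I}\kappa_0(J,I')\,(|I|/|I'|)^\varepsilon,
\]
as the single term with $|I'|=\max(|I|,|J|)$ shows. Thus $f_F\lesssim\kappa_0^{\otimes n}\tilde f$, and \eqref{eq:ftilde} gives the second inequality in \eqref{eq:holo}.
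\end{proof}

\subsection{Products of filtered measure spaces}

For $1\le i\le n$ let $(\Omega_i,\sigma_i)$ be a measure space with a filtration $(\cF^i_k)_{k\in\Z}$, where $\sigma_i$ is $\sigma$-finite on each $\cF_k^i$. Let $\alpha^i_k\ge0$ be bounded and $\cF^i_k$-measurable, and put $\bar\alpha^i_k=\sum_{j\ge k}\alpha^i_j$. As in \cite[(1.5)]{TT}, assume that
\begin{equation}\label{eq:TT}
\Ex[\bar\alpha^i_k\mid\cF^i_k]\approx\bar\alpha^i_k<\infty .
\end{equation}
Constants may now also depend on those in \eqref{eq:TT}.

Let $\sigma=\bigotimes_i\sigma_i$. For $k\in\Z^n$ let $\Ex_k$ be the conditional expectation on $\cF_k=\bigotimes_i\cF^i_{k_i}$, and put $\alpha_k=\bigotimes_i\alpha^i_{k_i}$ and $\bar\alpha_k=\bigotimes_i\bar\alpha^i_{k_i}$. Define
\[
T_\alpha f=\sum_{k\in\Z^n}\alpha_k\,\Ex_kf .
\]
A \emph{$k$-rectangle} is a product of sets $E_i\in\cF^i_{k_i}$ of finite measure. Let $v\ge0$ be integrable on every $k$-rectangle, for all $k$, and put $\mu=v\sigma$.

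\begin{theorem}\label{thm:filtered}
The best constant in $\|T_\alpha f\|_{L^q(\mu)}\le N\|f\|_{L^p(\sigma)}$ satisfies
\begin{align*}
N&\approx\sup_{k,E}\ \mu(E)^{-1/q'}\Big\|\one_E\sum_{j\ge k}\alpha_j\Ex_jv\Big\|_{L^{p'}(\sigma)}&&(p\le q<\infty),\\
N&\approx\Big\|\Big(\sum_k\alpha_k(\bar\alpha_k\Ex_kv)^{p'-1}\Big)^{1/p'}\Big\|_{L^r(\mu)}&&(0<q<p).
\end{align*}
Here $E$ runs over the $k$-rectangles with $\mu(E)>0$, and $1/r=1/q-1/p$.
\end{theorem}

For $n=1$ these are Theorems 1.1 and 1.2 of \cite{TT}, where the necessity of the second condition is proved for $q>1$.

\begin{proof}
Put $a^i_k=\alpha^i_k\,\Ex[\bar\alpha^i_k\mid\cF_k^i]^{s-1}$ and $a_k=\bigotimes_ia^i_{k_i}$. For $n=1$, \cite[Lemma 2.3]{TT} and \eqref{eq:TT} give
\[
\|T_\alpha g\|_s^s\approx\sum_k\int a_k(\Ex_kg)^s\,d\sigma\qquad(g\ge0).
\]
Applying this in one variable at a time gives the same equivalence for every $n$. Applying it to the coefficients $\one_{E_i}\alpha^i_j$, $j\ge k_i$, shows that the first quantity in the theorem is comparable to
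\[
\mathcal B=\sup_{k,E}\ \mu(E)^{-1/q'}\Big(\int_E\sum_{j\ge k}a_j(\Ex_jv)^s\,d\sigma\Big)^{1/s}.
\]
The second is comparable to $\|\mathcal W^{1/s}\|_{L^r(\mu)}$, where $\mathcal W=\sum_ka_k(\Ex_kv)^{s-1}$.

Consider the operator $J(f_k)=\sum_ka_kf_k$ on sequences of $\cF_k$-measurable functions, normed by $(\sum_k\int a_k|f_k|^p\,d\sigma)^{1/p}$. Its adjoint is $J^*g=(\Ex_k(gv))_k$. By \eqref{eq:maurey}, its norm into $L^q(\mu)$ satisfies $\|J\|\approx N$. For $p\le q$, testing $J^*$ on $\one_E$ gives $\mathcal B\le\|J\|$. For $q<p$ we use the bound
\[
|J(f_k)|^p\le\mathcal W^{p-1}\sum_ka_k|f_k|^p/\Ex_kv\qquad\mu\text{-a.e.}
\]
It yields the analogue of \eqref{eq:schur}, and hence $\|J\|\le\|\mathcal W^{1/s}\|_{L^r(\mu)}$.

For the reverse inequalities we use finite models. Restrict to $|k_i|\le L$ and to a $(-L,\dots,-L)$-rectangle. On its factors choose finite algebras $\cG^i_k\subset\cF^i_k$, increasing in $k$, and $\cG^i_k$-measurable functions $0\le\tilde a^i_k\le a^i_k$. Consider the pairs $(k,C)$, where $C$ is an atom of $\cG^i_k$ of positive measure on which $\tilde a^i_k>0$. They form a tree, with $(k,C)\le(k',C')$ when $k\ge k'$ and $C\subset C'$. Give it the weight
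\[
w_i(k,C)=\tilde a^i_k|_C\;\sigma_i(C)^{1-s},
\]
and push $\mu$ forward to the product tree as in \S\ref{ssec:transfer}. Write $\cG_k=\bigotimes_i\cG^i_{k_i}$ and $\tilde a_k=\bigotimes_i\tilde a^i_{k_i}$.

Up to an isometry, $\I$ is then the operator $(f_k)\mapsto\sum_k\tilde a_kf_k$ on $\cG_k$-measurable sequences, with $\tilde a_k$ in place of $a_k$ in the norm. Its norm is at most $\|J\|$, as one sees by applying $J$ to $(\tilde a_kf_k/a_k)$. The supremum of these norms over all models is $\|J\|$, by monotone convergence and the density of simple functions built from rectangles.

Let $p\le q$. By Jensen's inequality, the box constant of every model is at most $\mathcal B$. So Theorem \ref{thm:main} gives $\|J\|\lesssim\mathcal B$.

Let $q<p$. The Wolff potential of a model is $\sum_k\tilde a_k\,\Ex[v\mid\cG_k]^{s-1}$. For fixed $L$ and a fixed rectangle, choose a sequence of models along which $\tilde a_k\to a_k$ and $\Ex[v\mid\cG_k]\to\Ex_kv$ a.e. Apply Theorem \ref{thm:main} and Fatou's lemma, and then let the rectangle and $L$ grow. This gives $\|\mathcal W^{1/s}\|_{L^r(\mu)}\lesssim\|J\|$.
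\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} D. R. Adams and L. I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, 1996.

\bibitem{AMPS} N. Arcozzi, P. Mozolyako, K.-M. Perfekt and G. Sarfatti, \emph{Bi-parameter potential theory and Carleson measures for the Dirichlet space on the bidisc}, arXiv:1811.04990.

\bibitem{AMPVZ} N. Arcozzi, P. Mozolyako, G. Psaromiligkos, A. Volberg and P. Zorin-Kranich, \emph{Bi-parameter Carleson embeddings with product weights}, arXiv:1906.11150.

\bibitem{ARS} N. Arcozzi, R. Rochberg and E. Sawyer, \emph{Carleson measures for analytic Besov spaces}, Rev. Mat. Iberoam. 18 (2002), 443--510.

\bibitem{COV} C. Cascante, J. M. Ortega and I. E. Verbitsky, \emph{On $L^p$--$L^q$ trace inequalities}, J. London Math. Soc. 74 (2006), 497--511.

\bibitem{HV} T. S. H\"anninen and I. E. Verbitsky, \emph{Two-weight $L^p\to L^q$ bounds for positive dyadic operators in the case $0<q<1\le p<\infty$}, Indiana Univ. Math. J. 69 (2020).

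\bibitem{HW} L. I. Hedberg and T. H. Wolff, \emph{Thin sets in nonlinear potential theory}, Ann. Inst. Fourier 33 (1983), 161--187.

\bibitem{KS} R. Kerman and E. Sawyer, \emph{The trace inequality and eigenvalue estimates for Schr\"odinger operators}, Ann. Inst. Fourier 36 (1986), 207--228.

\bibitem{KM} V. Kokilashvili and A. Meskhi, \emph{Two-weight estimates for strong fractional maximal functions and potentials with multiple kernels}, J. Korean Math. Soc. 46 (2009), 523--550.

\bibitem{Ma} B. Maurey, \emph{Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$}, Ast\'erisque 11 (1974).

\bibitem{MPV1} P. Mozolyako, G. Psaromiligkos and A. Volberg, \emph{Counterexamples for multi-parameter weighted paraproducts}, C. R. Math. Acad. Sci. Paris 358 (2020).

\bibitem{MPV2} P. Mozolyako, G. Psaromiligkos and A. Volberg, \emph{Multi-parameter Carleson embeddings for $p\ne2$ on $T^2$ or for $p=2$ on $T^4$ and why the proofs fail}, arXiv:2108.04789.

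\bibitem{MPVZ} P. Mozolyako, G. Psaromiligkos, A. Volberg and P. Zorin-Kranich, \emph{Carleson embedding on tri-tree and on tri-disc}, arXiv:2001.02373.

\bibitem{MPVZ2} P. Mozolyako, G. Psaromiligkos, A. Volberg and P. Zorin-Kranich, \emph{Improved surrogate bi-parameter maximum principle}, arXiv:2101.01094.

\bibitem{MV} P. Mozolyako and A. Volberg, \emph{Differences between the potential theories on a tree and on a bi-tree}, arXiv:2109.00021.

\bibitem{PP} M. Paparizos and G. Psaromiligkos, \emph{Weighted Carleson embedding on product of trees in general dimension}, arXiv:2611.29082.

\bibitem{Sa} E. Sawyer, \emph{Weighted inequalities for the two-dimensional Hardy operator}, Studia Math. 82 (1985), 1--16.

\bibitem{TT} H. Tanaka and Y. Terasawa, \emph{Positive operators and maximal operators in a filtered measure space}, J. Funct. Anal. 264 (2013), 920--946.

\end{thebibliography}

\end{document}
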